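# The lasagna phase of the liquid drop model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ground state of the liquid drop model with a uniform background for all densities $\rho$ in an open interval around $1/2$. The energy per volume is $(9\pi/2)^{1/3}(\rho(1-\rho))^{2/3}$, and ground states in large containers are locally lamellar in all but a vanishing fraction of the volume. In every sufficiently large periodic cube, whatever its side length, every minimizer is exactly a periodic array of flat slabs. As a consequence, the model has a phase transition in the density.

## 1. Introduction

Let $\Lambda\subset\mathbb R^3$ be a container and let $\Omega\subset\Lambda$ have volume $\rho|\Lambda|$. The liquid drop energy is

$$\mathcal E_\Lambda(\Omega)=\operatorname{Per}(\Omega)+\frac12\iint\frac{(1_\Omega-\rho1_\Lambda)(x)\,(1_\Omega-\rho1_\Lambda)(y)}{|x-y|}\,dx\,dy .$$

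On a flat torus $\mathbb T$ of dimension $d$, write $\langle\cdot\rangle$ for the integral of a function or measure divided by $|\mathbb T|$. For $\Omega\subset\mathbb T$ of volume fraction $\rho$, put

$$P=\operatorname{Per}(\Omega)/|\mathbb T|,\qquad W=\big\langle|\nabla\Delta^{-1}(1_\Omega-\rho)|^2\big\rangle .$$

For $d=3$ the periodic liquid drop energy per volume is $P+2\pi W$. This is also the sharp-interface Ohta–Kawasaki energy of diblock copolymers.

We use two facts from Frank, Lewin and Seiringer [FLS]; see also [ACO, EFK].

* **(F1)** Let $\Lambda_j$ be dilates of a bounded Lipschitz domain by factors tending to infinity. Then $\min\mathcal E_{\Lambda_j}/|\Lambda_j|$ converges to a limit $\mathfrak e(\rho)=\mathfrak e(1-\rho)$. The minimum of $P+2\pi W$ on $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$ has the same limit as $L\to\infty$.
* **(F2)** $\mathfrak e(\rho)=O(\rho)$ as $\rho\to0$.

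Since [RPW, HSY], the ground states have been expected to pass through the "pasta phases" as $\rho$ grows: droplets, cylinders, and then slabs ("lasagna") on an interval around $1/2$. A *lamella* of period $h$ is a set

$$\{x:\ x\cdot e-c\in(0,\rho h)+h\mathbb Z\},\qquad |e|=1,\ c\in\mathbb R .$$

It has $P=2/h$ and $W=\rho^2(1-\rho)^2h^2/12$. The best period for $P+2\pi W$ is therefore $h_\rho=(6/\pi)^{1/3}(\rho(1-\rho))^{-2/3}$.

### Previous results

The low-density expansion of $\mathfrak e$ is due to [FLS], and Chodosh and Gianocca [CG] showed that the optimal isolated droplets are balls. Alberti, Choksi and Otto [ACO] proved that minimizers distribute their energy uniformly. Lamellae are known to be minimal in one dimension [RW, FL], on small two-dimensional tori [ST], and in thin domains [MS]. Stripe formation is also known for certain rapidly decaying interactions [GS, DR1, DR2].

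For the Coulomb interaction in large volume, the best result is the recent theorem of Reggiani [R]. At the single density $\rho=1/2$, and for $2\le d\le7$, he proves the sharp lamellar lower bound. He identifies the minimizers when the box fits the optimal period exactly, which for $\mathbb T_L$ means that $L/h_{1/2}$ is the length of an integer vector. He also treats Yukawa interactions. His Fourier certificate is tight only at odd harmonics, so it relies on the two phases having equal width.

### New results

**Theorem 1 (sharp inequality).** For every $d\ge2$ there is $\delta_d>0$ with the following property. If $|\rho-\frac12|\le\delta_d$, then every set of finite perimeter and volume fraction $\rho$ in any flat $d$-torus satisfies

$$P^2W\ge\tfrac13\rho^2(1-\rho)^2 .$$

Equality holds if and only if the set is a lamella.

**Theorem 2 (the lasagna phase).** Let $d=3$ and $|\rho-\frac12|\le\delta_3$. Then

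$$\mathfrak e(\rho)=\Big(\frac{9\pi}2\Big)^{1/3}\big(\rho(1-\rho)\big)^{2/3}.\tag{1}$$

Let $\Lambda_j$ be as in (F1), and suppose $\mathcal E_{\Lambda_j}(\Omega_j)/|\Lambda_j|\to\mathfrak e(\rho)$. Then for every $R\ge1$,

$$\frac1{|\Lambda_j|}\int_{\Lambda_j}\inf_S|(\Omega_j\triangle S)\cap B_R(x)|\,dx\to0,\tag{2}$$

where $S$ runs over the lamellae of period $h_\rho$.

Moreover, the maximal interval around $1/2$ on which (1) holds has endpoints $\rho_c$ and $1-\rho_c$ with $0<\rho_c<1/2$. The function $\mathfrak e$ is not real analytic at these points.

**Theorem 3 (exact periodicity in every large cube).** There are $\delta>0$ and $L_0$ such that the following holds for $|\rho-\frac12|\le\delta$ and all $L\ge L_0$. The minimizers of $P+2\pi W$ on $\mathbb T_L$ at volume fraction $\rho$ are exactly the lamellae

$$\{x:\ \mathbf j\cdot x/L-c\in(0,\rho)+\mathbb Z\},\qquad c\in\mathbb R,$$

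where $\mathbf j\in\mathbb Z^3\setminus\{0\}$ minimizes $2|\mathbf j|/L+\frac\pi6\rho^2(1-\rho)^2L^2/|\mathbf j|^2$.

The case $\rho=1/2$, $d\le7$ of Theorem 1 on cubic tori, and hence the value $\mathfrak e(1/2)$, is due to [R]. Theorem 3 is new even at $\rho=1/2$. We do not compute $\delta_d$ or $\delta$, and we do not locate the transition. Cylindrical trial states suggest $\rho_c\approx0.35$.

### Method

Our proof is independent of [R]. In Section 2 we use the electric field to write the excess energy density as a nonnegative measure $\mu$, plus a divergence, plus $(1-2\rho)$ times an asymmetry term. The measure $\mu$ is quadratic in the curvature of the layers, whereas the asymmetry term is linear in it. The latter therefore cannot be absorbed pointwise for any $\rho\ne1/2$. In Sections 3 and 4 we prove a rigidity estimate and use it to show that the linear part cancels between neighbouring interfaces. Theorem 3 also requires a comparison of the bending and compression moduli of the lamella, and the three-square theorem.

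Several tools are adapted from elsewhere. Section 2 uses a weighted Bochner identity as a null Lagrangian, in the spirit of [JK]. The harmonic replacement in Section 3 follows the idea of [FJM]. The field $V$ in Section 4 is a version of the saddle-splay null Lagrangian of liquid crystal theory.

## 2. A calibration identity

Throughout, $\rho\in[\frac14,\frac34]$, and constants do not depend on $\rho$. Set

$$a=2(1-\rho),\quad b=2\rho,\quad m=a-b,\quad \ell=\frac4{ab}=\frac2a+\frac2b,\quad k_0=\frac{2\pi}\ell .$$

A *configuration* on an open set $\mathcal O\subset\mathbb R^d$ is a pair $w\in BV_{\rm loc}(\mathcal O;\{a,-b\})$, $p\in L^2_{\rm loc}(\mathcal O;\mathbb R^d)$ with

$$\operatorname{curl}p=0,\qquad\operatorname{div}p=w .$$

Note that $w^2=ab+mw$. A periodic set $\Omega$ gives the configuration $w=2(1_\Omega-\rho)$, $p=\nabla\Delta^{-1}w$.

Lamellae of period $\ell$ give the *standard lamellae* $p_0=\alpha_0(x\cdot e-c)e$, $w_0=\operatorname{div}p_0$. Here $\alpha_0$ is the odd $\ell$-periodic sawtooth

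$$\alpha_0(t)=at\quad(|t|\le1/a),\qquad \alpha_0(t)=b(\ell/2-t)\quad(|t-\ell/2|\le1/b).$$

Its values are uniformly distributed in $[-1,1]$.

By elliptic regularity, $p\in W^{1,r}_{\rm loc}$ for all $r<\infty$, so $p$ is continuous. The matrix $M=\nabla p$ is symmetric with trace $w\neq0$. Hence $\{p=0\}$ is a null set. Write

$$s=|p|,\qquad n=p/s,\qquad E=M-w\,n\otimes n,\qquad \tau=-n\cdot En,\qquad Dw=-\nu|Dw| .$$

With respect to the splitting $\mathbb Rn\oplus n^\perp$,

$$M=\begin{pmatrix}w-\tau&\beta^T\\ \beta&A\end{pmatrix},\qquad \operatorname{tr}A=\tau,\qquad |E|^2=\tau^2+2|\beta|^2+|A|^2 .$$

Define three functions of $s$:

| | $f$ | $g$ | $\kappa$ |
|---|---|---|---|
| $s\le1$ | $(3s-s^3)/2$ | $s^2/4$ | $s^2$ |
| $s\ge1$ | $1$ | $1/s-3/(4s^2)$ | $1/s$ |

Both $f$ and $g$ are $C^1$, and

$$f/s-f'=2g+sg'=\kappa,\qquad \kappa/4\le g\le\kappa,\qquad f'=\tfrac32(1-s^2)_+ .$$

Put $X=f(s)n$ and

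$$Q=(\kappa-g)\tau^2+\kappa|\beta|^2+g|A|^2 .$$

Since $\tau^2\le(d-1)|A|^2$, we have $\kappa|E|^2/(4d)\le Q\le\kappa|E|^2$. The *defect measure* is

$$\mu=(1-X\cdot\nu)|Dw|+\Big(Q+\tfrac32ab\,(s^2-1)_+\Big)dx .$$

It is nonnegative, because

$$1-X\cdot\nu\ge1-f(s)\ge(1-s)_+^2,\qquad 1-X\cdot\nu\ge\tfrac12|\nu-X|^2 .\tag{3}$$

**Lemma 4.** There is a vector field $J$ with $|J|\le C(1+|M|)$ such that, in distributions,

$$|Dw|+\tfrac32ab\,(s^2-1)=\mu-m\kappa\tau+\operatorname{div}J .\tag{4}$$

If the configuration is periodic, so is $J$.

*Proof.* Since $\nabla s=Mn$,

$$\operatorname{div}X=f'(w-\tau)+(f/s)\tau=f'w+\kappa\tau .$$

Let $Z=wp-Mp$, which has components $s(\tau,-\beta)$. Mollifying $p$ shows that $\operatorname{div}Z=w^2-|M|^2$. Therefore

$$\operatorname{div}(gZ)=g\big(2w\tau-\tau^2-2|\beta|^2-|A|^2\big)+sg'\big((w-\tau)\tau-|\beta|^2\big)=\kappa w\tau-Q .$$

Set $J=gZ-(w-m)X$. Using $(w-m)w=ab$, we get

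$$\operatorname{div}J=-Q-X\cdot Dw-abf'+m\kappa\tau,$$

which is (4). The bound on $J$ follows from $gs\le1$. ∎

We also need a trace formula. Let $\phi\in W^{1,1}$ be continuous and compactly supported, or periodic in the periodic setting. Integration by parts gives

$$\int\phi\,|Dw|=\int\phi\,(1-X\cdot\nu)|Dw|+\int w\operatorname{div}(\phi X).\tag{5}$$

Since $|\operatorname{div}X|\le C(1+Q)$, for $\phi\ge0$ this yields

$$\int\phi\,|Dw|\le C\int\phi\,d\mu+C\int(\phi+|\nabla\phi|).\tag{6}$$

## 3. Local rigidity

**Proposition 5.** Let $R\ge1$, let $(w,p)$ be a configuration on $B_{R+3}$, and put $\varepsilon^2=\mu(B_{R+3})$. There is a standard lamella $(w_0,p_0)$, with direction $e$, for which the following hold. Here $\perp$ denotes projection onto $e^\perp$, and $C=C(d,R)$.

**(a)** $\|p\|_{C^{1/2}(B_R)}\le C(1+\varepsilon)$ and $|Dw|(B_R)\le C(1+\varepsilon^2)$.

**(b)** $\displaystyle\int_{B_{R+1}}|M-w\,e\otimes e|^2+|p^\perp|^2\le C\varepsilon^2$.

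**(c)** $\displaystyle\int_{B_R}\big(\min(|s-1|,1)^2+|\nu^\perp|^2\big)|Dw|\le C\varepsilon^2$.

**(d)** $\|p-p_0\|_{L^1(B_R)}\le C\varepsilon$ and $\|w-w_0\|_{L^1(B_R)}\le C\sqrt\varepsilon$.

*Proof of (a).* We have $\int_{B_{R+3}}s^2\le C(1+\varepsilon^2)$. Interior elliptic estimates give

$$\|p\|_{C^{1/2}(B_{R+2})}+\|M\|_{L^2(B_{R+2})}\le C(1+\varepsilon).$$

The perimeter bound follows from (6). These bounds imply (b)–(d) when $\varepsilon\ge1$, so from now on we assume $\varepsilon\le1$.

*Proof of (b).* Choose $r=r(d,R)\le1/4$ such that $p$ oscillates by at most $1/4$ on each ball $B_{4r}(y)$ with $y\in B_{R+1}$. It suffices to prove the estimate on each $B_r(y)$, with a direction depending on $y$. Indeed, the matrices $e\otimes e$ for two balls with substantial overlap then differ by at most $C\varepsilon$, and a finite chain of balls gives (b). There are two cases. All balls below are centred at $y$.

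*Case 1: $s\ge1/4$ on $B_{4r}$.* Here $\kappa$ is bounded below, so $\|E\|_{L^2(B_{4r})}\le C\varepsilon$. Also $\nabla n=(I-n\otimes n)E/s$. The Poincaré inequality gives a unit vector $e$ with $\|n-e\|_{L^2(B_{4r})}\le C\varepsilon$, and the estimate follows.

*Case 2: $s\le1/2$ on $B_{4r}$.* By (3), $|Dw|(B_{4r})\le C\varepsilon^2$. The relative isoperimetric inequality gives a constant $w_*\in\{a,-b\}$ with $\|w-w_*\|_{L^2(B_{4r})}\le C\varepsilon$. Solve $\Delta\psi=w-w_*$ in $B_{4r}$ with zero boundary values, and write

$$p=w_*q+\nabla\psi,\qquad \|\psi\|_{W^{2,2}(B_{4r})}\le C\varepsilon .$$

Then $q$ is curl-free and $\operatorname{div}q=1$. So $q$ is harmonic, and each of its derivatives is bounded on $B_{3r}$. Put $H=\nabla q$ and $G=H^2-H$.

The tensor

$$p_iM_{jk}-p_jM_{ik}=p_iE_{jk}-p_jE_{ik}\tag{7}$$

has $L^2(B_{4r})$ norm at most $C\varepsilon$. Hence $F_{ijk}=q_iH_{jk}-q_jH_{ik}$ has $L^2(B_{3r})$ norm at most $C\varepsilon$. Summing over repeated indices, we compute

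$$2G_{jk}=\partial_kF_{iji}-\partial_iF_{ijk}.$$

Thus

$$\Big|\int\phi\,G\Big|\le C\varepsilon\|\phi\|_{C^1}\qquad\text{for }\phi\in C_c^\infty(B_{3r}).\tag{8}$$

The tensor $T_{ijk}=\partial_iH_{jk}$ is totally symmetric. As in the classical formula for Christoffel symbols,

$$\Gamma_{ijk}:=\partial_kG_{ij}+\partial_jG_{ik}-\partial_iG_{jk}=(2H-I)_{il}T_{ljk}.$$

Since $(2H-I)^2=I+4G$, it follows that

$$T_{ijk}=(2H-I)_{il}\Gamma_{ljk}-4G_{il}T_{ljk}.$$

The right side is linear in $G$ and $\nabla G$, with coefficients that are bounded together with their derivatives. So (8) gives $|\int\phi\,T|\le C\varepsilon\|\phi\|_{C^2}$. As $T$ is harmonic, the mean value property with a radial test function gives $|T|\le C\varepsilon$ on $B_r$.

Therefore $|H-H(y)|\le C\varepsilon$ on $B_r$, and then $|G(y)|\le C\varepsilon$ by (8). Each eigenvalue of $H(y)$ is thus within $C\varepsilon$ of $0$ or $1$. Since $\operatorname{tr}H=1$, there is a unit vector $e$ with $|H(y)-e\otimes e|\le C\varepsilon$. This gives $\|M-w\,e\otimes e\|_{L^2(B_r)}\le C\varepsilon$. Inserting this in the left side of (7) gives $\|p^\perp\|_{L^2(B_r)}\le C\varepsilon$.

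*Proof of (c).* Let $\phi_1=(s-1)_+^2+|p^\perp|^2$. Since $s$ is bounded,

$$\phi_1+|\nabla\phi_1|\le C\big((s-1)_++Q+|p^\perp|^2+|M-w\,e\otimes e|^2\big).$$

Apply (6) to $\phi_1$ times a cutoff supported in $B_{R+1}$. By (b), $\int_{B_R}\phi_1|Dw|\le C\varepsilon^2$. Now use (3) and $|\nu^\perp|\le|\nu-X|+\frac32|p^\perp|$.

*Proof of (d).* Define two smooth functions of $p$:

$$z_+(p)=\cos\frac{k_0s}a+i\,(n\cdot e)\sin\frac{k_0s}a,\qquad z_-(p)=-\cos\frac{k_0s}b+i\,(n\cdot e)\sin\frac{k_0s}b .$$

They agree when $s=1$, because $k_0/a+k_0/b=\pi$. On the axis $p=\alpha e$,

$$z_+=\exp(ik_0\alpha/a),\qquad z_-=\exp\big(ik_0(\ell/2-\alpha/b)\big).$$

Let $z=z_+(p)$ where $w=a$, and $z=z_-(p)$ where $w=-b$. Then $\big||z|-1\big|\le C|p^\perp|$, and the product rule gives

$$|Dz-ik_0ze\,dx|\le C\big(|M-w\,e\otimes e|+|p^\perp|\big)dx+C|s-1|\,|Dw| .$$

By (a)–(c), the function $z\exp(-ik_0x\cdot e)$ has total variation at most $C\varepsilon$ on $B_R$. By the Poincaré inequality there is $c\in\mathbb R$ with

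$$\|z-\exp(ik_0(x\cdot e-c))\|_{L^1(B_R)}\le C\varepsilon .$$

Choose a Lipschitz function $\mathcal A:\mathbb C\to\mathbb R$ with $\mathcal A(\exp(ik_0t))=\alpha_0(t)$. Then $\mathcal A(z_\pm(\alpha e))=\alpha$ for $|\alpha|\le1$. Hence

$$|p-\mathcal A(z)e|\le C\big(|p^\perp|+(s-1)_+\big),$$

which proves the first estimate in (d).

For the second, note that $|w-w_0|=\operatorname{sgn}(w_0)\operatorname{div}(p_0-p)$. Approximate $1_{B_R}\operatorname{sgn}w_0$ by a test function in $B_R$ with $L^1$ error at most $C\eta$ and gradient at most $C/\eta$. This gives $\|w-w_0\|_{L^1(B_R)}\le C(\eta+\varepsilon/\eta)$. Optimize over $\eta$. ∎

## 4. The asymmetry term is controlled by the defect

Pointwise, $\kappa\tau$ is only bounded by $C\sqrt Q$. The following cancellation is the key step for $\rho\neq1/2$.

**Proposition 6.** There are constants $C_0$ and $C$, depending only on $d$, with the following property. Let $(w,p)$ be a configuration on $\mathcal O$. Let $\zeta\ge0$ be Lipschitz and compactly supported, with $\mathcal O':=\operatorname{supp}\zeta+B_9\subset\mathcal O$. Then

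$$\Big|\int\zeta\,\kappa\tau\Big|\le C_0\int\zeta\,d\mu+C\|\nabla\zeta\|_\infty\big(|\mathcal O'|+\mu(\mathcal O')\big).$$

*Proof.* Call a function or signed measure *negligible* if its total variation on $B_1(x)$ is at most $C\mu(B_8(x))$ for every $x\in\operatorname{supp}\zeta+B_1$. We write $\equiv$ for equality up to negligible terms and divergences of vector fields bounded by $C$.

It suffices to prove $\kappa\tau\equiv0$. Indeed, by Fubini's theorem a negligible measure $\lambda$ satisfies

$$\int\zeta\,d|\lambda|\le C\int\Big(\sup_{B_1(x)}\zeta\Big)\mu(B_8(x))\,dx\le C\int_{\mathcal O'}\big(\zeta+9\|\nabla\zeta\|_\infty\big)d\mu .$$

*Step 1: a smooth director.* Take a smooth partition of unity $(\zeta_i)$ subordinate to balls $B_1(x_i)$, with bounded overlap and uniformly bounded derivatives. Whenever $B_6(x_i)\subset\mathcal O$, let $e_i$ be the direction given by Proposition 5 at $x_i$ with $R=3$. Set

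$$\Pi=\sum_i\zeta_i\,e_i\otimes e_i,\qquad \gamma^2=\sum_i1_{B_1(x_i)}\big(1-(n\cdot e_i)^2\big).$$

By Proposition 5(b), $s^2\gamma^2$ is negligible. Comparing neighbouring $e_i$ by the same estimate, and using $\sum\nabla\zeta_i=0$, we get

$$|\nabla\Pi|\le C\min(\varepsilon,1)\quad\text{on }B_1(x),\qquad\varepsilon^2=\mu(B_8(x)).\tag{9}$$

So $|\nabla\Pi|^2$ is negligible too. Directly from the definitions,

$$|\Pi-n\otimes n|\le C\gamma,\qquad |1-n\cdot\Pi n|+|n\cdot(\partial_j\Pi)n|\le C\gamma^2 .\tag{10}$$

*Step 2: moving the derivative onto $\Pi$.* Let $y(s)=\min(s^3,1)$ and $Y=y(s)n=\kappa p$. Then $|y'|\le3\kappa$, and

$$\nabla Y=y'w\,n\otimes n+O(\kappa|E|),\qquad (I-n\otimes n):\nabla Y=\kappa\tau .$$

On $\{s=1\}$ we have $Mn=0$ almost everywhere, so either one-sided value of $y'$ may be used there. By (10) and $\kappa\le s^2$,

$$|(\Pi-n\otimes n):\nabla Y|\le C\kappa(\gamma^2+\gamma|E|)\le C(s^2\gamma^2+Q).$$

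Hence

$$\kappa\tau\equiv(I-\Pi):\nabla Y\equiv Y\cdot\operatorname{div}\Pi .$$

*Step 3: a null Lagrangian.* Define

$$V_i=\Pi_{ik}\partial_j\Pi_{jk}-\Pi_{jk}\partial_j\Pi_{ik}.$$

The second derivatives cancel in $\operatorname{div}V$. Therefore

$$|V|\le C|\nabla\Pi|,\qquad|\operatorname{div}V|\le C|\nabla\Pi|^2 .$$

In $Y\cdot V$, replace the undifferentiated factors $\Pi$ by $n\otimes n$. This gives

$$Y\cdot V=Y\cdot\operatorname{div}\Pi-y\,n_j\,\big(n\cdot(\partial_j\Pi)n\big)+O(y\gamma|\nabla\Pi|).$$

Since $y\le\min(s,s^2)$, the last two terms are negligible by (10). Thus $\kappa\tau\equiv Y\cdot V$.

*Step 4: $Y$ is almost the gradient of a bounded function.* Put

$$\Psi(s)=\int_1^{\min(s,2)}y(t)\,dt,\qquad\Phi=\Psi(s)/w .$$

Since $1/w=(w-m)/(ab)$,

$$D\Phi=1_{\{s<2\}}\Big(Y+\frac yw\,En\Big)dx+\frac{\Psi(s)}{ab}\,Dw .$$

We have $|\Psi(s)|\le\min(|s-1|,1)$ and $1_{\{s\ge2\}}dx\le C\mu$. With $\varepsilon$ as in (9), Proposition 5(a),(c) and Cauchy–Schwarz give

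$$|D\Phi-Y\,dx|(B_1(x))\le C(\varepsilon+\varepsilon^2).$$

By (9), $V\cdot(D\Phi-Y\,dx)$ is then negligible. We conclude that

$$\kappa\tau\equiv V\cdot D\Phi=\operatorname{div}(\Phi V)-\Phi\operatorname{div}V\equiv0 .\qquad∎$$

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Define $\Theta$ by

$$P^2W=\tfrac13\rho^2(1-\rho)^2(1+\Theta).$$

It is invariant under dilation, so we may dilate until $P=2/\ell$. Then $\langle|Dw|\rangle=ab$ and $\Theta=3\langle s^2\rangle-1$. Averaging (4) gives

$$\tfrac12ab\,\Theta=\langle\mu\rangle-m\langle\kappa\tau\rangle .$$

Apply Proposition 6 to the periodic extension, with a cutoff $\zeta(x/r)$. Dividing by $r^d$ and letting $r\to\infty$ gives $|\langle\kappa\tau\rangle|\le C_0\langle\mu\rangle$. Hence

$$\tfrac12ab\,\Theta\ge(1-C_0|m|)\langle\mu\rangle .\tag{11}$$

Take $\delta_d=\min(\frac14,\frac1{8C_0})$, so that $C_0|m|\le\frac12$. Then $\Theta\ge0$.

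If $\Theta=0$, then $\mu=0$. By Proposition 5(d), the configuration agrees with a standard lamella on every ball, so it is a standard lamella. Conversely, lamellae give equality. ∎

**Proof of Theorem 2.** Put $h=2/P$. By Theorem 1,

$$P+2\pi W\ge\frac2h+\frac\pi6\rho^2(1-\rho)^2h^2\ge\frac3{h_\rho}.$$

Axis-parallel lamellae on $\mathbb T_L$ approach this value as $L\to\infty$. With (F1), this proves (1).

To prove (2), rescale lengths so that $h_\rho$ becomes $\ell$, and drop the index $j$. Put $w=2(1_\Omega-\rho1_\Lambda)$ and $p=\nabla\Delta^{-1}w$ on $\mathbb R^3$. This is a configuration on $\Lambda$. Since $\pi(h_\rho/\ell)^3=\frac32ab$, the hypothesis becomes

$$2\operatorname{Per}(\Omega)+\tfrac32ab\int_{\mathbb R^3}s^2=\big(\tfrac32ab+o(1)\big)|\Lambda| .$$

Also $\|M\|_{L^2(\mathbb R^3)}=\|w\|_{L^2(\mathbb R^3)}$. Consequently $\mu(\Lambda)+\int_\Lambda|J|\le C|\Lambda|$.

Fix $r\ge10$ and test (4) with

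$$\zeta(x)=\min\big\{1,\ (\operatorname{dist}(x,\Lambda^c)-r)_+/r\big\}.$$

Since $\int_\Lambda(1-\zeta)=o(|\Lambda|)$, the left side is at most $o(|\Lambda|)$. Proposition 6 then gives

$$\int\zeta\,d\mu\le\big(C/r+o(1)\big)|\Lambda| .$$

For all $x\in\Lambda$ outside a set of volume $o(|\Lambda|)$, we have $\zeta=1$ on $B_{R+3}(x)$. By Proposition 5(d) and Jensen's inequality, the upper limit in (2) is at most $C_Rr^{-1/4}$. Letting $r\to\infty$ proves (2).

By (F2), formula (1) fails for small $\rho$, so $\rho_c>0$. If $\mathfrak e$ were analytic at $\rho_c$, then (1) would extend to a neighbourhood of $\rho_c$, contradicting maximality. The symmetry in (F1) gives the statement at $1-\rho_c$. ∎

## 6. Proof of Theorem 3

Minimizers exist by the direct method. It suffices to show that they are lamellae, since the theorem lists the best lamellae on $\mathbb T_L$.

Suppose instead that there are non-lamellar minimizers along a sequence with $\rho\to1/2$ and $L\to\infty$. All $o(\cdot)$ terms refer to this sequence, and pointwise ones are uniform in space. In particular $a,b\to1$, $\ell\to4$ and $k_0\to\pi/2$.

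### Step 1. An upper bound on the defect

Put $N=(PL/2)^2$ and $c_\rho=\frac\pi6\rho^2(1-\rho)^2$. Then

$$P+2\pi W=\varphi(N)+\frac{c_\rho L^2}N\,\Theta,\qquad \varphi(N)=\frac{2\sqrt N}L+\frac{c_\rho L^2}N .$$

The lamella with integer vector $\mathbf j$ has energy $\varphi(|\mathbf j|^2)$. Minimality and $\Theta\ge0$ therefore imply $N/(L/h_\rho)^2\to1$.

Let $N_-\le N<N_+$ be consecutive sums of three squares. By the Legendre–Gauss theorem, every positive integer congruent to $1$ or $2$ modulo $4$ is a sum of three squares. So $N_+-N_-\le3$. Set

$$\lambda_\pm=N_\pm/N,\qquad \mathcal G=(1-\lambda_-)(\lambda_+-1)\le\frac9{4N^2}.$$

On $[N_-,N_+]$ we have $\varphi''=(\frac32+o(1))c_\rho L^2/N^3$. The minimal energy is at most $\min\varphi(N_\pm)$, and hence at most the linear interpolant of $\varphi$ at $N$. This gives $\Theta\le(\frac34+o(1))\mathcal G$.

Dilate as in the proof of Theorem 1. The torus $\mathbb T$ now has side $\ell\sqrt N$, and $\langle|Dw|\rangle=ab$. Write $\bar\mu=\langle\mu\rangle$, which is positive because the set is not a lamella. By (11),

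$$0<\bar\mu\le\big(\tfrac38+o(1)\big)\mathcal G,\qquad \mu(\mathbb T)\le CN^{-1/2}\to0 .\tag{12}$$

We will contradict this by proving $(1+o(1))\bar\mu\ge(\frac38+\frac1{60})\mathcal G$.

### Step 2. A common direction

Let $\varepsilon(x)^2=\mu(B_9(x))$. Then $\sup\varepsilon\to0$ and $\langle\varepsilon^2\rangle\le C\bar\mu$. Let $(w_x,p_x)$, with direction $e_x$, be the standard lamella from Proposition 5 on $B_6(x)$. By parts (a) and (d), $p-p_x=o(1)$ uniformly on $B_6(x)$. In particular $s\le1+o(1)$.

Let $K$ be the uniform probability measure on the sphere of radius $\ell/2$, convolved with a smooth probability density supported in $B_1$. By Archimedes' theorem, the spherical measure projects onto any line as the uniform measure on an interval of length $\ell$. So convolution with $K$ replaces any $\ell$-periodic function or measure of $x\cdot e'$ by its mean, for every unit vector $e'$. With Proposition 5(d), every fixed smooth function $F$ therefore satisfies

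$$\big(K*F(p)\big)(x)=\frac12\int_{-1}^1F(te_x)\,dt+O(\varepsilon(x)),\qquad \nabla K*F(p)=O(\varepsilon).\tag{13}$$

In particular, $\tilde\Pi=3K*(p\otimes p)$ satisfies $\tilde\Pi(x)=e_x\otimes e_x+O(\varepsilon)$ and $\nabla\tilde\Pi=O(\varepsilon)$. The Sobolev inequality on the three-dimensional cube is scale invariant, so

$$\|\tilde\Pi-\langle\tilde\Pi\rangle\|_{L^6(\mathbb T)}\le C\mu(\mathbb T)^{1/2}\to0 .$$

As $\tilde\Pi$ is uniformly Lipschitz, the convergence is uniform. After changing signs of the $e_x$, there is thus a unit vector $e$ with $e_x=e+o(1)$ for all $x$. Write

$$\alpha=p\cdot e,\qquad p'=p-\alpha e=o(1).$$

### Step 3. A phase function that counts the layers

We first remove possible small inclusions from the middle of the layers. Suppose $|\alpha(y)|<1/2$ and $y\in B_5(x)$. On $B_{1/10}(y)$ the function $w_x$ is constant and $s\le3/4$. By Proposition 5(d), this constant is the value that $w$ takes on most of $B_{1/10}(y)$. Call it $w_*(y)$. Then $w_*$ is periodic and locally constant on $\{|\alpha|<1/2\}$.

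By (3) and the relative isoperimetric inequality in these small balls, the measures $|Dw|$ and $1_{\{w\ne w_*\}}dx$ have mass $O(\varepsilon(x)^2)$ on $B_5(x)\cap\{|\alpha|<1/2\}$. Choose $\psi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$, and set

$$\tilde w=w+\psi(\alpha)(w_*-w).$$

We have $|\nabla\alpha|\le C+|M-w\,e_x\otimes e_x|^2$. With Proposition 5(b), this gives

$$\|\tilde w-w\|_{L^1(B_5(x))}+|D(\tilde w-w)|(B_5(x))\le C\varepsilon(x)^2 .\tag{14}$$

Consider the function $(a-\tilde w)/(ab)$ on $\{\alpha>-\frac14\}$, and its negative on $\{\alpha<\frac14\}$. On the overlap they differ by a locally constant function with values in $\{0,\ell\}$. Since $\mathbb R^3$ is simply connected, there is a function $\vartheta_0$ that agrees locally with them up to constants in $\ell\mathbb Z$. It satisfies

$$ab\,D\vartheta_0=-\operatorname{sgn}(\alpha)D\tilde w ,$$

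and its increments under the periods of $\mathbb T$ are constants in $\ell\mathbb Z$. Put $\vartheta=K*\vartheta_0$. We claim that

$$|\nabla\vartheta(x)-e_x|+|\nabla^2\vartheta(x)|\le C\varepsilon(x),\tag{15}$$

$$|\nabla\vartheta|^2-1=\frac2{ab}K*(|Dw|-ab)+O(\varepsilon^2).\tag{16}$$

To prove (15), let $\chi$ be a fixed smooth function of $p_x\cdot e_x$ that equals its sign where $|p_x\cdot e_x|\ge1/8$. Then $\chi$ is smooth in space. On $B_5(x)$ it equals $\operatorname{sgn}\alpha$ on the support of $D\tilde w$, and $\tilde w=w_x$ on the support of $\nabla\chi$. So on that ball

$$ab\,D\vartheta_0=e_x|Dw_x|-D\big(\chi(\tilde w-w_x)\big).$$

Convolve with $K$ and with $\nabla K$, and use $K*|Dw_x|=ab$. In the last term write $\tilde w-w_x=\operatorname{div}(p-p_x)+(\tilde w-w)$ and integrate by parts. Proposition 5(d) and (14) then give (15).

For (16), let $\perp$ refer to $e_x$. We have

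$$0\le1-\operatorname{sgn}(\alpha)\,\nu\cdot e_x\le C\big(|\nu^\perp|^2+|\nu-X|^2\big).$$

Indeed, if $|\nu^\perp|$ and $|\nu-X|$ are both at most $1/4$, then $\nu\cdot e_x$ has the sign of $X\cdot e$, which is the sign of $\alpha$. Otherwise the bound is trivial. By Proposition 5(c), (3) and (14),

$$ab\,e_x\cdot\nabla\vartheta(x)=(K*|Dw|)(x)+O(\varepsilon^2).$$

Now (16) follows from (15) and the identity $|\nabla\vartheta|^2-1=2(e_x\cdot\nabla\vartheta-1)+|\nabla\vartheta-e_x|^2$.

### Step 4. Compression and bending

Let $\sigma(s)=(1-s)\sqrt{(2+s)/3}$, and set

$$I_1=\langle\sigma^2|Dw|\rangle,\qquad I_2=\langle s^2\tau^2\rangle .$$

We first show that

$$\tfrac32I_1+\tfrac78I_2\le(1+o(1))\bar\mu .\tag{17}$$

Each of the three terms of $\mu$ is used once.

* Since $|A|^2\ge\tau^2/2$ and $s\le1+o(1)$, we have $Q\ge(\frac78-o(1))s^2\tau^2$.
* On $\{s\le1\}$ we have $\frac32\sigma^2=1-f\le1-X\cdot\nu$.
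* For $\{s>1\}$, use (5) with $\phi=(s-1)_+^2=o(1)$. Here $w\operatorname{div}(\phi X)=2w^2(s-1)_++O((s-1)_+|\tau|)$. The error has mean $o(\bar\mu)$ by Cauchy–Schwarz, because $\langle(s-1)_+^2\rangle=o(\bar\mu)$. Hence
$$\tfrac32\langle1_{\{s>1\}}\sigma^2|Dw|\rangle=3\langle(s-1)_+\rangle+o(\bar\mu)=\tfrac32ab\,\langle(s^2-1)_+\rangle+o(\bar\mu).$$

Adding these proves (17).

For smooth periodic functions, write $F_1\simeq F_2$ if $F_1-F_2=\operatorname{div}v+v_0$, with smooth periodic $v,v_0$ satisfying $\langle|v|^2\rangle\le C\bar\mu$ and $\langle v_0^2\rangle=o(\bar\mu)$. Terms of size $O(\varepsilon^2)$ or $o(1)\varepsilon$ may be put into $v_0$. We claim that

$$|\nabla\vartheta|^2-1\simeq\frac2{ab}K*(\sigma|Dw|),\qquad \Delta\vartheta\simeq5K*(\alpha s^2\tau).\tag{18}$$

For the first relation, $\operatorname{div}((w-m)p)=ab-p\cdot\nu\,|Dw|$ gives

$$|Dw|-ab=(1-s)|Dw|+(s-p\cdot\nu)|Dw|-\operatorname{div}((w-m)p).$$

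We have $0\le s-p\cdot\nu\le C(1-X\cdot\nu)$ and $1-s-\sigma=O((1-s)^2)$. After convolution with $K$, both contribute $O(\varepsilon^2)$. Moreover $wp=\operatorname{div}(p\otimes p-\frac12s^2I)$, so (13) gives $K*((w-m)p)=O(\varepsilon)$. The first relation now follows from (16).

For the second, consider the polynomial

$$U(p)=\alpha^3p'-\alpha^2|p'|^2e .$$

It is homogeneous of degree four and $U(p)\cdot p=0$. Its Jacobian $U'$ therefore satisfies $U'(p):n\otimes n=0$. Also

$$U'(p)=\alpha^3(I-e\otimes e)+O(s^2|p'|).$$

Using $\operatorname{tr}E=0$ and $p\cdot Ep=-s^2\tau$, we obtain

$$\operatorname{div}U(p)=U'(p):E=\alpha s^2\tau+O(s^2|p'||E|).$$

The error has mean square $o(\bar\mu)$. By (13) and (15), $5K*U(p)=U(\nabla\vartheta)+O(\varepsilon)$. Since $\nabla\vartheta=e+o(1)$, it follows that

$$5K*(\alpha s^2\tau)\simeq\operatorname{div}U(\nabla\vartheta)\simeq\Delta\vartheta-\partial_e^2\vartheta .$$

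Finally, (15) gives $\partial_e^2\vartheta\simeq\frac12\partial_e(|\nabla\vartheta|^2-1)\simeq0$. This proves (18).

By (13), (15) and (16), we have $K*|Dw|=1+o(1)$ and $K*s^4=\frac15+o(1)$. Cauchy–Schwarz inside the convolutions then shows that the two right sides in (18) have mean squares at most $(4+o(1))I_1$ and $(5+o(1))I_2$, respectively.

We remove the divergence terms by a further averaging. Let $\eta_r$ be a standard mollifier at scale $r=N^{1/4}$, and put $\theta=\eta_r*\vartheta$. If $F_1\simeq F_2$, then $\eta_r*(F_1-F_2)$ has mean square $o(\bar\mu)$, because $\|\nabla\eta_r\|_{L^1}\to0$. The Poincaré inequality gives

$$0\le\big(\eta_r*|\nabla\vartheta|^2-|\nabla\theta|^2\big)(x)\le\frac Cr\int_{B_r(x)}|\nabla^2\vartheta|^2 .$$

The right side has mean at most $Cr^2\bar\mu$ and supremum at most $C\mu(\mathbb T)/r$. By (12), its mean square is $o(\bar\mu)$.

Define

$$A_1=\big\langle(|\nabla\theta|^2-1)^2\big\rangle,\qquad A_2=k_0^{-2}\big\langle(\Delta\theta)^2\big\rangle .$$

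We have shown that $A_1\le4I_1+o(\bar\mu)$ and $k_0^2A_2\le5I_2+o(\bar\mu)$. With (17) and $k_0\to\pi/2$, this gives

$$\frac38A_1+\frac{7\pi^2}{160}A_2\le(1+o(1))\bar\mu .\tag{19}$$

Averaging (16) and using $\langle|Dw|\rangle=ab$, we also get

$$\langle|\nabla\theta|^2\rangle=1+O(\sqrt N\,\bar\mu).\tag{20}$$

### Step 5. The spectral gap

The eigenvalues of $\mathcal L=-k_0^{-2}\Delta$ on $\mathbb T$ are the numbers $|\mathbf j|^2/N$ with $\mathbf j\in\mathbb Z^3$. None lies in $(\lambda_-,\lambda_+)$, so $(\mathcal L-\lambda_-)(\mathcal L-\lambda_+)\ge0$.

By Step 3, the function $z=\exp(ik_0\theta)$ is periodic. It satisfies

$$\mathcal Lz=\big(|\nabla\theta|^2-ik_0^{-1}\Delta\theta\big)z .$$

Testing the operator inequality on $z$ gives

$$0\le\big\langle(|\nabla\theta|^2-\lambda_-)(|\nabla\theta|^2-\lambda_+)\big\rangle+A_2=A_1+A_2-\mathcal G+(2-\lambda_--\lambda_+)\big\langle|\nabla\theta|^2-1\big\rangle .$$

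Since $|\lambda_\pm-1|\le3/N$, (20) yields

$$\mathcal G\le A_1+A_2+o(\bar\mu).\tag{21}$$

Next write $\theta=\xi\cdot x+u$, with $u$ periodic and $\xi\in N^{-1/2}\mathbb Z^3$. The first positive eigenvalue of $\mathcal L$ is $1/N$, so

$$|\xi|^2\le\langle|\nabla\theta|^2\rangle=|\xi|^2+\langle|\nabla u|^2\rangle\le|\xi|^2+NA_2 .$$

The number $|\xi|^2$ is an eigenvalue of $\mathcal L$, so there are two cases.

* If $|\xi|^2\ge\lambda_+$, then (20) gives $\lambda_+-1\le C\sqrt N\bar\mu$.
* If $|\xi|^2\le\lambda_-$, then (20) gives $1-\lambda_-\le NA_2+C\sqrt N\bar\mu$.

In both cases the other factor of $\mathcal G$ is at most $3/N$. Hence

$$\mathcal G\le3A_2+o(\bar\mu).\tag{22}$$

Since $7\pi^2/160>\frac38+\frac1{20}$, inequalities (19), (21) and (22) give

$$(1+o(1))\bar\mu\ge\frac38(A_1+A_2)+\frac1{20}A_2\ge\Big(\frac38+\frac1{60}\Big)\mathcal G-o(\bar\mu).$$

This contradicts (12) and proves Theorem 3. ∎
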